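\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Up}{\mathsf{U}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Cl}{\mathscr{C}\!\ell_F^+(p^\infty)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
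\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}

\title[Eisenstein cohomology and non-vanishing]{$L$-functions of $\GL_n\times\GL_m$:\\ ordinary Eisenstein cohomology and non-vanishing of twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F67; Secondary: 11F33, 11F70, 11F75}

\begin{document}

\begin{abstract}
Let $\Pi$ be a unitary cohomological cuspidal representation of $\GL_{2n}$ over a totally real field, with at least two critical points, which is ordinary at $p$ for the parabolic of type $(n,n)$. Dimitrov, Januszewski and Raghuram proved that $L(\tfrac12,\Pi\otimes\chi)\neq0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor, provided that $\Pi$ has a Shalika model and is unramified at $p$. We remove both provisos. More generally, we prove the same statement for Rankin--Selberg $L$-functions of $\GL_n\times\GL_m$, for all $n$ and $m$ and over any number field, assuming that $\tfrac32$ is critical and that a condition of Panchishkin type holds at $p$. We also control the twists by all ray class characters of $p$-power conductor. The proof uses no $p$-adic $L$-function. It studies the restriction map from the ordinary cohomology of $\GL_{n+m}$ to one boundary stratum.
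\end{abstract}

\maketitle

\section*{Introduction}

Shimura \cite{Sh} showed that the central $L$-value of a modular form can be made non-zero by a character twist. Rohrlich \cite{Ro} showed, for elliptic curves over $\Q$, that all but finitely many twists of $p$-power conductor have this property. In higher rank, analytic methods produce non-zero central twists for $\GL_3$ (Luo \cite{Luo}) and for $\GL_4/\Q$ (Radziwi\l\l--Yang \cite{RY}), by averaging over many moduli. Dimitrov, Januszewski and Raghuram \cite[Thm.~A]{DJR} obtained an analogue of Rohrlich's theorem for $\GL_{2n}$ by constructing a $p$-adic $L$-function. Their construction starts from a period integral, and for that reason their theorem is confined to representations with a Shalika model, all of which are essentially self-dual. Our first result shows that no such structure is needed.

Throughout, $F$ is a number field and $\Sigma$ is the set of its complex embeddings. We fix a prime $p$ and an isomorphism $\C\simeq\bar\Q_p$, which gives a partition $\Sigma=\coprod_{\gp\mid p}\Sigma_\gp$.

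\begin{theoremletter}\label{thm:A}
Let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_{2n}/F$ which is cohomological of weight $\mu$, where
\begin{equation}\label{eq:gap}
\mu_{\tau,n}>0>\mu_{\tau,n+1}\quad\text{for all }\tau\in\Sigma.
\end{equation}
Suppose that $\Pi_\gp$ is ordinary of type $(n,n)$ for each $\gp\mid p$ (see Definition~\ref{def:ord}). Then
\[
L\left(\tfrac12,\Pi\otimes(\chi\circ\N_{F/\Q})\right)\neq0
\]
for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{theoremletter}

If $F$ is totally real, then \eqref{eq:gap} is equivalent by purity to $\mu_{\tau,n}>\mu_{\tau,n+1}$. If $\Pi_\gp$ is unramified, our ordinarity is the $Q$-ordinarity of \cite{DJR}. So Theorem~\ref{thm:A} is \cite[Thm.~A]{DJR} with three hypotheses deleted: the Shalika model, the unramifiedness at $p$, and the restriction on $F$.

\medskip

Theorem~\ref{thm:A} is a special case of a theorem on Rankin--Selberg products. Call a unitary cuspidal representation \emph{regular} if its twist by $|\det|^w$ is regular algebraic in the sense of Clozel \cite{Cl} for some $w\in\frac12\Z$. Let $\pi$ and $\pi'$ be regular unitary cuspidal representations of $\GL_n/F$ and $\GL_m/F$, with infinitesimal characters
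\[
a_{\tau,1}>\dots>a_{\tau,n}\qquad\text{and}\qquad b_{\tau,1}>\dots>b_{\tau,m}\qquad(\tau\in\Sigma).
\]
The hypothesis at infinity says that $\frac32$ is a critical point for $L(s,\pi\times\pi'^\vee)$:
\begin{itemize}
\item[(W)] Every difference $a_{\tau,i}-b_{\tau,k}$ lies in $\frac12+\Z$ and is different from $\pm\frac12$.
\end{itemize}
For each $\tau$, list these $n+m$ numbers in decreasing order and record which of them come from $\pi$ and which from $\pi'$. This gives a word in the letters $a$ and $b$. The lengths of its maximal runs of $a$'s form an ordered partition of $n$, and those of its maximal runs of $b$'s form an ordered partition of $m$. The hypothesis at $p$ is an automorphic version of Panchishkin's condition:
\begin{itemize}
\item[(P)] For each $\gp\mid p$ the word is the same for all $\tau\in\Sigma_\gp$, and $\pi_\gp$ and $\pi'_\gp$ are ordinary of the types given by these two partitions.
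\end{itemize}
Let $\Cl$ be the narrow ray class group of conductor $p^\infty$, and let $\varepsilon:\Cl\to\Z_p^\times$ be the cyclotomic character. For a finite order character $\chi$ of $\Cl$ put
\[
\cL(\chi)=L\left(\tfrac12,(\pi\otimes\chi)\times\pi'^\vee\right).
\]

\begin{theoremletter}\label{thm:B}
Assume {\rm(W)} and {\rm(P)}. There is a finite set $D\subset\Cl$, with $\varepsilon(\gamma)$ of infinite order for every $\gamma\in D$, such that $\cL(\chi)\neq0$ whenever $\chi(\gamma)\ne1$ for all $\gamma\in D$.

In particular there is a constant $C$ such that, for every finite order character $\chi_0$ of $\Cl$, one has
\[
\cL\bigl(\chi_0\cdot(\chi\circ\N_{F/\Q})\bigr)\neq0
\]
for all but at most $C$ Dirichlet characters $\chi$ of $p$-power conductor.
\end{theoremletter}

The ranks $n$ and $m$ are arbitrary, as is the way in which the two infinitesimal characters interlace. The highest weights need not be regular. When the letters $a$ are consecutive, (P) puts no condition on $\pi_\gp$ (see Corollary~\ref{cor:free}).

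\medskip

Here is the method. Let $P$ be the parabolic of type $(n,m)$ in $\GL_{n+m}$. Up to a common twist, consider the cuspidal representations
\[
\sigma_{\chi,j}=\bigl(\pi\otimes\chi|\cdot|^{j-\frac12}\bigr)\boxtimes\pi',\qquad j=0,1,
\]
of its Levi subgroup. By (W), both contribute to the cohomology of the boundary stratum of $P$. We ask how much of this contribution comes from global classes. For $j=1$ all of it does, because the Eisenstein series are holomorphic. For $j=0$ none of it does if $\cL(\chi)=0$ (Theorem~\ref{thm:eis}).

Condition (P) ensures that the contribution has a non-zero ordinary part, for the parabolic defined by the runs of the word (Proposition~\ref{prop:vector}). By Hida theory, the ordinary parts of the cokernels are generically the fibres of a single finitely generated Iwasawa module. The fibres with $j=1$ show that this module is torsion, and so the fibres with $j=0$ are generically zero (Theorem~\ref{thm:torsion}). No period and no local zeta integral has to be computed.

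\medskip

We turn to related work. Williams \cite{Wi} extended the theorem of \cite{DJR} to arbitrary number fields, keeping the Shalika and unramifiedness hypotheses. Januszewski \cite{Ja} proved generic and cyclotomic non-vanishing for $\GL_{n+1}\times\GL_n$, for balanced weights and nearly ordinary representations. D.~Liu \cite{Liu} constructs measures for $\GL_n\times\GL_n$ over fields containing a CM field and applies them to non-vanishing. These papers, like \cite{DJR}, use integral representations, together with the idea of Manin and Greenberg of comparing the central point $p$-adically with a non-central one. We keep the latter idea.

The link between rank one Eisenstein cohomology and ratios of consecutive critical values is due to Harder, and for $\GL_n\times\GL_m$ to Harder--Raghuram \cite{HR} and Raghuram \cite{Ra}. Harder \cite{Ha} also proposed applying the interpolation of ordinary cohomology to special values. That a central zero kills part of a constant term is a familiar principle, used for instance by Skinner and Urban \cite{SU}. The arguments of \S\ref{sec:hida} are those of Hida \cite{Hi95,Hi98}; we give them in full because we need them for a boundary stratum too.

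One expects the conclusion of Theorem~\ref{thm:A} to hold at every prime and in every weight. We do not prove this. Without \eqref{eq:gap} the Eisenstein series above may fail to be cohomological, and without ordinarity we have no finitely generated module to work with. In particular, Rockwood's results \cite{Roc} at certain non-ordinary primes, for representations with a Shalika model, are not covered here.

\section{\bf Automorphic cohomology}\label{sec:coh}

Put $N=n+m$ and $G=\Res_{\cO_F/\Z}\GL_N$, and let $\A$ be the ring of adeles of $\Q$. Let $P=MU_P$ and $P'$ be the standard parabolic subgroups of types $(n,m)$ and $(m,n)$. Let $\mathfrak g$ be the complexified Lie algebra of $G(\R)$, let $K_\infty^\circ$ be the identity component of its standard maximal compact subgroup, and put $X=G(\R)/K_\infty^\circ$. We do not divide by the centre. Induction is normalized, and $L(s,\cdot)$ is the product over the finite places. In this section only (W) is assumed.

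\subsection{Weights}
Fix $w\in\frac12\Z$ such that all $b_{\tau,k}+w$ lie in $\frac{N-1}2+\Z$. For $j\in\{0,1\}$ and a finite order character $\chi$ of $\Cl$, define the cuspidal representation
\begin{equation}\label{eq:sigma}
\sigma_{\chi,j}=\bigl(\pi\otimes\chi|\cdot|^{w+j-\frac12}\bigr)\boxtimes\bigl(\pi'\otimes|\cdot|^{w}\bigr)
\end{equation}
of $M(\A)$. Let $\nu_j=(\nu_{j,\tau})_{\tau\in\Sigma}$, where $\nu_{j,\tau}$ is the decreasing rearrangement of the numbers $a_{\tau,i}+w+j-\frac12$ and $b_{\tau,k}+w$. By (W) these are distinct elements of $\frac{N-1}2+\Z$, and \emph{for both values of $j$ they interlace in the same way as the $a_{\tau,i}$ and $b_{\tau,k}$}.

Let $\rho$ be the half-sum of the positive roots of $G$. Then $\nu_j-\rho$ is dominant and integral. We let $V_j$ be the irreducible algebraic representation of $G$ of lowest weight $\rho-\nu_j$. Its dual has infinitesimal character $\nu_j$.

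By Clozel's purity lemma \cite[Lem.~4.9]{Cl}, $\pi_\infty$ and $\pi'_\infty$ are tempered.

\subsection{Cohomology and automorphic forms}
For $J\in\{G,P\}$ and an open compact subgroup $K\subset G(\A_f)$, put
\[
S^J_K=J(\Q)\backslash\bigl(X\times G(\A_f)/K\bigr),\qquad
\rH(J,V_j)=\bigoplus_q\varinjlim_K\rH^q(S^J_K,V_j).
\]
The space $S_K^P$ is homotopy equivalent to the Borel--Serre stratum attached to $P$. Pull-back gives a map of admissible $G(\A_f)$-modules
\[
\res:\rH(G,V_j)\longrightarrow\rH(P,V_j).
\]
For a $(\mathfrak g,K_\infty^\circ)$-module $\mathcal B$, write $\rH(\mathcal B,V_j)=\rH^\bullet(\mathfrak g,K_\infty^\circ;\mathcal B\otimes V_j)$.

Let $\cA_G$ and $\cA_P$ be the spaces of automorphic forms on $G(\Q)\backslash G(\A)$ and on $M(\Q)U_P(\A)\backslash G(\A)$. Let $\ell_1,\ell_2$ be the functions $\log|\det|$ on the two blocks of $M(\A)$, extended to $G(\A)$ by the Iwasawa decomposition. For a cuspidal representation $\sigma$ of $M(\A)$, let $I(\sigma)\subset\cA_P$ be the induced representation, and put
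\[
\cI(\sigma)=I(\sigma)\otimes\C[\ell_1,\ell_2]\subset\cA_P .
\]
For $\phi\in I(\sigma)$ and $z\in\C^2$, let $E(\phi,z)$ be the Eisenstein series attached to $\phi\, e^{z_1\ell_1+z_2\ell_2}$. The same notation applies to $P'$. We use three known facts.

\begin{itemize}
\item[(F1)] One has $\rH(J,V_j)=\rH(\cA_J,V_j)$, and $\res$ is induced by the constant term $\cA_G\to\cA_P$. For $J=G$ this is Franke's theorem \cite[Thm.~18]{Fr}. The assertions on $P$ follow from the same theorem for $M$, because averaging over $U_P(\Q)\backslash U_P(\A)$ does not change cohomology classes on $S^P_K$ (see \cite{Sch}).
\item[(F2)] The modules $\cA_G$ and $\cA_P$ decompose as direct sums along the cuspidal support, compatibly with the constant term \cite[Ch.~III]{MW95}, \cite[Thm.~1.4]{FS}. The summand of $\cA_P$ attached to $\sigma$ is $\cI(\sigma)$. We write $\pr_\sigma$ for the projection onto it, and $\cA_G[\sigma]$ for the summand of $\cA_G$ attached to the conjugacy class of $(M,\sigma)$.
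\item[(F3)] Suppose that the exponent of $\sigma$ lies in the positive chamber and that all the $E(\phi,z)$ are holomorphic at $z=0$. Then their Taylor coefficients at $z=0$ span $\cA_G[\sigma]$ \cite[\S1.3 and Thm.~1.4]{FS}.
\end{itemize}
The references work modulo the split centre $\R_{>0}$. The versions above follow, since $G(\A)=G(\A)^1\times\R_{>0}$ and the exponential polynomials on $\R$ have the same Lie algebra cohomology as all smooth functions.

\subsection{Cohomology of induced representations}
Let $\sigma=\sigma_{\chi,j}$, and let $\sigma'$ be the representation of the Levi subgroup of $P'$ obtained by exchanging the two factors in \eqref{eq:sigma}.

\begin{lemma}\label{lem:induced}
The map $\rH(I(\sigma),V_j)\to\rH(\cI(\sigma),V_j)$ is surjective. As a $G(\A_f)$-module, its target is a non-zero finite direct sum of copies of $I(\sigma)_f$. The same holds for $\sigma'$.
\end{lemma}

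\begin{proof}
As a map of $(\mathfrak g,K_\infty^\circ)$-modules, the inclusion $I(\sigma)\subset\cI(\sigma)$ is the identity of $I(\sigma)_f$ tensored with the map induced from $\sigma_\infty\otimes\C\subset\sigma_\infty\otimes\C[\ell_1,\ell_2]$. It suffices to show that this archimedean map is surjective and non-zero on cohomology.

We follow \cite[III.3.3]{BW}. By Kostant's theorem and the regularity of $\nu_j$, exactly one irreducible constituent $V^M$ of $\rH^\bullet(\mathfrak u_P,V_j)$ has infinitesimal character dual to that of $\sigma_\infty\delta_P^{1/2}$. In particular $\sigma\delta_P^{1/2}$ is regular algebraic. Write $\mathfrak m=\mathfrak m^1\oplus\mathfrak a$, where $\mathfrak a$ is the Lie algebra of the $\Q$-split centre of $M$ and $\mathfrak m^1$ annihilates $\ell_1$ and $\ell_2$. Then $\mathfrak a$ acts trivially on $\sigma_\infty\delta_P^{1/2}\otimes V^M$. Put $K_M=K_\infty^\circ\cap M(\R)$, and let $Y$ be $\C$ or $\C[\ell_1,\ell_2]$. By the lemmas of Shapiro and Wigner and the K\"unneth formula, the cohomology of the representation induced from $\sigma_\infty\otimes Y$ is, up to a shift in degree and functorially in $Y$,
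\begin{equation}\label{eq:kunneth}
\rH^\bullet\bigl(\mathfrak m^1,K_M;\sigma_\infty\delta_P^{1/2}\otimes V^M\bigr)\otimes\rH^\bullet(\mathfrak a,Y).
\end{equation}
By the Poincar\'e lemma $\rH^\bullet(\mathfrak a,\C[\ell_1,\ell_2])$ consists of the constants in degree $0$. This proves surjectivity.

It remains to see that the first factor in \eqref{eq:kunneth} is non-zero. With $K_M^\circ$ in place of $K_M$ this is \cite[Lem.~3.14]{Cl}. The group $K_M/K_M^\circ$ has one factor $\{\pm1\}$ for each real place, detected by the sign of the determinant of either block. By (W), one of $\pi,\pi'$ has infinitesimal character in $\frac12+\Z$. Being tempered, it has at each real place a Langlands parameter which is a sum of representations induced from $\C^\times$, so it is invariant under the sign twist there. The $K_M/K_M^\circ$-module $\rH^\bullet(\mathfrak m^1,K_M^\circ;\sigma_\infty\delta_P^{1/2}\otimes V^M)$ is thus isomorphic to all its twists, and hence has non-zero invariants. The proof for $\sigma'$ is identical.
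\end{proof}

\subsection{Hecke operators on the boundary}\label{sec:hecke}
Fix a tame level $K^p=\prod_{v\nmid p\infty}K_v$ such that
\begin{itemize}
\item[(K1)] $G(\Q)\cap gK^pG(\Z_p)g^{-1}$ is torsion-free for all $g\in G(\A_f)$;
\item[(K2)] $I(\sigma_{\chi,j})_v^{K_v}\ne0$ for all $v\nmid p\infty$, all $\chi$ and $j=0,1$.
\end{itemize}
This is possible since, away from $p\infty$, the $\sigma_{\chi,j}$ are unramified twists of $\sigma_{1,0}$. Let $S$ be a finite set of places, containing those above $p\infty$, outside which $K_v=\GL_N(\cO_v)$.

Let $v\notin S$, write $P_v$ and $M_v$ for the local groups, and put $K_{P,v}=K_v\cap P_v$ and $K_{M,v}=K_v\cap M_v$. For $x=(x_1,x_2)\in M_v$ write $K_{P,v}xK_{P,v}=\coprod_i y_iK_{P,v}$. If $f$ is right $K_v$-invariant, put
\[
(T_xf)(g)=\sum_if(gy_i)\qquad\text{whenever }g_v\in P_v,
\]
and extend $T_xf$ by right $K_v$-invariance. This operator commutes with left translation by $P(\Q)$ and with right translation at the other places. It therefore acts on the cohomology of $S_K^P$, with all the coefficients used in this paper.

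On left $U_P(\A)$-invariant functions, $T_x$ acts as a fixed positive integer times the Hecke operator $[K_{M,v}xK_{M,v}]$ of $M$. Indeed the map $K_{P,v}xK_{P,v}/K_{P,v}\to K_{M,v}xK_{M,v}/K_{M,v}$ has fibres of constant size. So $T_x$ acts on $I(\sigma_{\chi,j})^{K_v}$ by the scalar
\begin{equation}\label{eq:eigen}
\lambda_{\chi,j}(x)=\lambda_{1,0}(x)\cdot(\chi|\cdot|^j)(\det x_1).
\end{equation}
As $\sigma_{1,0}\delta_P^{1/2}$ is regular algebraic, all the $\lambda_{1,0}(x)$ lie in one number field \cite[Thm.~3.13]{Cl}.

\begin{lemma}\label{lem:isolate}
Let $\sigma=\sigma_{\chi,j}$. The operators $T_x$ on $\rH(P,V_j)^{K^p}$ commute. They act by the scalars $\lambda_{\chi,j}(x)$ on the direct summand $\rH(\cI(\sigma),V_j)^{K^p}$, and this system of eigenvalues does not occur in the kernel of $\pr_\sigma$.
\end{lemma}

\begin{proof}
By (F1) they act through the unramified Hecke algebra of $M$, which is commutative. The second claim follows from the surjectivity in Lemma~\ref{lem:induced}. Each summand of $\cA_P^{K^p}$ in (F2) is a generalized eigenspace for this algebra, with the Satake parameters of its cuspidal support. These parameters determine the cuspidal support in $M$, by Jacquet and Shalika \cite[II, Thm.~4.4]{JS}. This gives the last claim.
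\end{proof}

\subsection{Eisenstein classes and the central value}

\begin{theorem}\label{thm:eis}
Let $\sigma=\sigma_{\chi,j}$ and consider the map
\[
\pr_\sigma\circ\res:\rH(G,V_j)\longrightarrow\rH(\cI(\sigma),V_j).
\]
\begin{itemize}
\item[(i)] If $j=1$, it is surjective.
\item[(ii)] If $j=0$ and $\cL(\chi)=0$, it is zero.
\end{itemize}
\end{theorem}

\begin{proof}
Put $(P^+,\sigma^+,\sigma^-)=(P,\sigma,\sigma')$ if $j=1$, and $(P^+,\sigma^+,\sigma^-)=(P',\sigma',\sigma)$ if $j=0$. Up to a twist by a character of $G(\A)$ we have $\sigma^+=\pi_1|\cdot|^{1/2}\boxtimes\pi_2$, where $\{\pi_1,\pi_2\}=\{\pi\otimes\chi,\pi'\}$. Note that $\sigma^+\ne\sigma^-$, even when $n=m$.

Put $s=\frac12+z_1-z_2$, and write $L^*$ for completed $L$-functions. The standard intertwining operator factors as
\begin{equation}\label{eq:M}
\mathcal M(z)=\frac{L^*(s,\pi_1\times\pi_2^\vee)}{\epsilon(s,\pi_1\times\pi_2^\vee)\,L^*(s+1,\pi_1\times\pi_2^\vee)}\cdot\bigotimes_v\mathcal N_v(z).
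\end{equation}
The local components of $\pi_1$ and $\pi_2$ are unitary and generic, so the normalized operators $\mathcal N_v$ are holomorphic for $\Re(s)\geqslant0$ \cite[Prop.~I.10]{MW89}. At $s=\frac12$ the numerator is holomorphic \cite[Appendice]{MW89} and the denominator is non-zero \cite{JS}. Hence $\mathcal M(z)$ is holomorphic at $z=0$. So are the $E(\phi,z)$ for $\phi\in I(\sigma^+)$, since their poles are those of their constant terms \cite[Ch.~IV]{MW95}.

Let $c^\pm:\cA_G[\sigma]\to\cI(\sigma^\pm)$ be the constant term followed by $\pr_{\sigma^\pm}$. The constant term formula \cite[II.1.7]{MW95} gives
\[
c^+\bigl(\partial_{z_1}^{k_1}\partial_{z_2}^{k_2}E(\phi,z)|_{z=0}\bigr)=\phi\,\ell_1^{k_1}\ell_2^{k_2},\qquad
c^-\bigl(E(\phi,0)\bigr)=\mathcal M(0)\phi .
\]
By the first identity and (F3), $c^+$ is an isomorphism. By (F1) and (F2), the map $\pr_\sigma\circ\res$ vanishes on the cohomology of all summands of $\cA_G$ other than $\cA_G[\sigma]$. On that summand it is induced by $c^+$ if $j=1$, and by $c^-$ if $j=0$. This proves (i).

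Suppose that $j=0$ and $\cL(\chi)=0$. The archimedean $L$-factors are finite at $\frac12$, by temperedness. So the functional equation shows that the numerator in \eqref{eq:M} vanishes at $s=\frac12$, that is, $\mathcal M(0)=0$. Thus $c^-\circ(c^+)^{-1}$ vanishes on $I(\sigma^+)\subset\cI(\sigma^+)$. By Lemma~\ref{lem:induced} it induces the zero map on cohomology, and then so does $c^-$.
\end{proof}

\section{\bf Local considerations}\label{sec:local}

\subsection{Ordinarity}\label{sec:ord}
Let $v_p$ be the valuation of $\C\simeq\bar\Q_p$ with $v_p(p)=1$.

\begin{definition}\label{def:ord}
Let $n=n_1+\dots+n_k$, and let $B_1,\dots,B_k$ be the corresponding consecutive blocks of $\{1,\dots,n\}$. We say that $\pi_\gp$ is \emph{ordinary of type $(n_1,\dots,n_k)$} if its normalized Jacquet module, for the standard parabolic of that type, has an irreducible subquotient whose central character $(\omega_1,\dots,\omega_k)$ satisfies
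\begin{equation}\label{eq:ord}
v_p\bigl(\omega_l(p)\bigr)=-\sum_{\tau\in\Sigma_\gp}\sum_{i\in B_l}a_{\tau,i}\qquad(1\leqslant l\leqslant k).
\end{equation}
\end{definition}

The condition is invariant under finite order twists. It is also invariant under twisting by a real power $|\det|^s$, which adds $s$ to every $a_{\tau,i}$. The sum of the equations \eqref{eq:ord} always holds, because the $p$-adic avatar of an algebraic Hecke character has unit values. In particular every $\pi_\gp$ is ordinary of type $(n)$.

To compare with \cite{DJR}, let $\Pi$ be as in Theorem~\ref{thm:A}. As there, ``weight $\mu$'' means that $\Pi_\infty\otimes V^\mu$ has cohomology, so the infinitesimal character is
\begin{equation}\label{eq:a-mu}
a_{\tau,i}=\mu^\vee_{\tau,i}+n+\tfrac12-i,\qquad\mu^\vee_{\tau,i}=-\mu_{\tau,2n+1-i}.
\end{equation}
Let $\varpi_\gp$ be a uniformizer. An unramified $\Pi_\gp$ is then ordinary of type $(n,n)$ if and only if some $n$ of its Satake parameters have a product of valuation
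\[
-v_p(\varpi_\gp)\sum_{\tau\in\Sigma_\gp}\Bigl(\tfrac{n^2}2+\mu^\vee_{\tau,1}+\dots+\mu^\vee_{\tau,n}\Bigr).
\]
In the notation of \cite[\S4.2]{DJR} the Satake parameters are the $q_\gp^{(1-2n)/2}\alpha_{\gp,i}$, and this is exactly $Q$-ordinarity.

\subsection{Level subgroups}\label{sec:levels}
From now on we assume (P). For $\gp\mid p$, the runs of the word cut $\{1,\dots,N\}$ into blocks, and so define a standard parabolic subgroup of $\GL_N(F_\gp)$. Let $R=LU\subset G(\Q_p)$ be the product of these parabolics, and let $U^-$ be the opposite of $U$. Let
\[
d:L\longrightarrow(F\otimes\Q_p)^\times
\]
be the product of the determinants of the blocks belonging to the letter $a$.

Choose $t\in L$ with $t_\gp=\diag(p^{\xi_{\gp,1}},\dots,p^{\xi_{\gp,N}})$, where the integers $\xi_{\gp,i}$ are constant on each block and decrease strictly from one block to the next. For a weight $\nu$ put
\[
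\langle\nu,\xi\rangle=\sum_{\gp\mid p}\sum_{\tau\in\Sigma_\gp}\sum_{i}\nu_{\tau,i}\,\xi_{\gp,i},\qquad\text{and let}\qquad e_j=\langle\rho-\nu_j,\xi\rangle\in\Z.
\]

Take the subquotients provided by Definition~\ref{def:ord} for all $\pi_\gp$ and $\pi'_\gp$, twist them as in $\sigma_{1,0}$, and interleave their factors according to the word. This gives an irreducible representation $\theta$ of $L$. By the geometric lemma \cite[2.12]{BZ}, the normalized Jacquet module of $I(\sigma_{\chi,j})_p$ for $R$ has
\[
\theta_{\chi,j}=\theta\otimes\bigl((\chi|\cdot|^j)\circ d\bigr)
\]
as a subquotient. The entries of $\nu_j$ are interleaved according to the same word. So \eqref{eq:ord} shows that $t$ acts on $\theta_{\chi,j}$ by a scalar $\alpha_{\chi,j}$ with
\begin{equation}\label{eq:alpha}
v_p(\alpha_{\chi,j})=-\langle\nu_j,\xi\rangle .
\end{equation}

Fix $h\geqslant1$ such that $\theta$ has a non-zero vector fixed by the principal congruence subgroup $L_0\subset L$ of level $p^h$. Let $K_0$ be the group of elements of $G(\Z_p)$ which are congruent modulo $p^h$ to an element of $U_0=U\cap G(\Z_p)$. It has an Iwahori factorization $K_0=U_0L_0U_0^-$. For $\beta\geqslant0$ put
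\[
K_\beta=K_0\cap t^{-\beta}K_0t^\beta=U_0L_0U_\beta^-,\qquad U^-_\beta=t^{-\beta}U_0^-t^\beta .
\]
The group $K_\beta^\sharp=K_\beta\cap tK_\beta t^{-1}=(tU_0t^{-1})L_0U_\beta^-$ satisfies
\begin{equation}\label{eq:cosets}
K_\beta=\coprod_{u\in U_0/tU_0t^{-1}}uK_\beta^\sharp,\qquad t^{-1}K_\beta^\sharp t=K_{\beta+1},
\end{equation}
and $[U_0:tU_0t^{-1}]=\delta_R(t)^{-1}=p^{\langle2\rho,\xi\rangle}$. Sums over $u$ will always run over $U_0/tU_0t^{-1}$.

Modulo $p^\beta$ the group $K_\beta$ is block upper triangular. Hence every representation of $L_0$ with open kernel extends to $K_\beta$ for large $\beta$, with $U_0$ and $U_\beta^-$ acting trivially. This applies in particular to $\chi\circ d$.

\subsection{Existence of an ordinary vector}
Fix $\chi$ and $j$, and let $\beta$ be large. Given an admissible $G(\A_f)$-module $Y$, consider the finite-dimensional space of $K^p$-fixed vectors on which $K_\beta$ acts by $\chi\circ d$. It is stable under
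\[
\Up=p^{-e_j}\sum_uut .
\]
Let $Y^{\ord}_{\chi,j,\beta}$ be the sum of the generalized eigenspaces of $\Up$ whose eigenvalues are $p$-adic units. This is an exact functor of $Y$.

\begin{prop}\label{prop:vector}
For all large $\beta$ one has $\rH(\cI(\sigma_{\chi,j}),V_j)^{\ord}_{\chi,j,\beta}\ne0$.
\end{prop}

\begin{proof}
Let $I=I(\sigma_{\chi,j})_p$, and let $I_\beta$ be its $(K_\beta,\chi\circ d)$-eigenspace. By Lemma~\ref{lem:induced} and (K2), it suffices to find a unit eigenvalue of $\Up$ on $I_\beta$.

Let $\bar I$ be the $(L_0,\chi\circ d)$-eigenspace of the module of coinvariants $I_U$. It is finite-dimensional. Since $\delta_R^{1/2}\theta_{\chi,j}$ is a subquotient of $I_U$, the element $t$ has the eigenvalue $p^{-\langle\rho,\xi\rangle}\alpha_{\chi,j}$ on $\bar I$.

Lift a basis of $\bar I$ to $(L_0,\chi\circ d)$-eigenvectors in $I$. For large $\beta$ the lifts are fixed by $U_\beta^-$. By the Iwahori factorization their averages over $U_0$ lie in $I_\beta$, and they have the same images in $I_U$. So $I_\beta\to\bar I$ is surjective. This map carries $\Up$ to $p^{-e_j+\langle2\rho,\xi\rangle}t$. Therefore $\Up$ has the eigenvalue
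\[
p^{-e_j+\langle\rho,\xi\rangle}\alpha_{\chi,j}=p^{\langle\nu_j,\xi\rangle}\alpha_{\chi,j},
\]
which is a unit by \eqref{eq:alpha}.
\end{proof}

\section{\bf Ordinary cohomology in families}\label{sec:hida}

Let $E\subset\bar\Q_p$ be a finite extension of $\Q_p$ containing all conjugates of $F$ and all the $\lambda_{1,0}(x)$, and let $\cO$ be its ring of integers. In this section $J$ is $G$ or $P$. Every map below comes from a change of coefficients or from right translations at $p$. Hence it commutes with $\res$ and, when $J=P$, with the $T_x$.

\subsection{Independence of the level}
For a $K_\beta$-module $A$, consider the complex of $A$-valued functions $f(y,g)$, where $y$ is a singular simplex of $X$ and $g\in G(\A_f)$, such that
\[
f(\gamma y,\gamma gk)=k_p^{-1}f(y,g)\qquad(\gamma\in J(\Q),\ k\in K^pK_\beta).
\]
By (K1) it is an exact functor of $A$. Its total cohomology $\rH_\beta(J,A)$ is that of the local system defined by $A$ on $S^J_{K^pK_\beta}$. This space has the homotopy type of a finite complex \cite{BS}.

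Suppose that $\varphi$ is an endomorphism of $A$ such that
\begin{equation}\label{eq:phi}
\varphi\circ(t^{-1}kt)=k\circ\varphi\qquad\text{for all }k\in K_\beta^\sharp.
\end{equation}
In every level $\beta'\geqslant\beta$ we then have the operator
\[
(\Up f)(y,g)=\sum_uu\,\varphi\bigl(f(y,gut)\bigr).
\]
If $A$ is finitely generated over $\Z_p$, then so is $\rH_\beta(J,A)$. We let $\rH_\beta(J,A)^{\ord}$ be its largest direct summand on which $\Up$ is invertible.

\begin{lemma}\label{lem:level}
Pull-back gives an isomorphism $\rH_\beta(J,A)^{\ord}\simeq\rH_{\beta+1}(J,A)^{\ord}$.
\end{lemma}

\begin{proof}
Let $f$ have level $\beta+1$ and let $k\in K_\beta$. Using \eqref{eq:cosets}, write $ku=u'k'$ with $k'\in K_\beta^\sharp$. Then $u\mapsto u'$ permutes the coset representatives, and $t^{-1}k't\in K_{\beta+1}$. By \eqref{eq:phi},
\[
u\,\varphi\bigl(f(y,gkut)\bigr)=uk'^{-1}\varphi\bigl(f(y,gu't)\bigr)=k^{-1}u'\varphi\bigl(f(y,gu't)\bigr).
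\]
So $\Up f$ has level $\beta$. The resulting map $\rH_{\beta+1}\to\rH_\beta$, composed with pull-back in either order, equals $\Up$. The lemma follows.
\end{proof}

If $A$ is a finite continuous $\Z_p[L_0]$-module, we view it as a $K_\beta$-module for large $\beta$, take $\varphi=1$, and put $\rH^{\ord}(J,A)=\rH_\beta(J,A)^{\ord}$. This is a finite group independent of $\beta$. For profinite $A$ we define $\rH^{\ord}(J,A)$ as the inverse limit over the finite quotients of $A$. Inverse limits of finite groups are exact, so short exact sequences of coefficients give long exact sequences.

\subsection{Independence of the weight}
View $V_j$ as a representation over $E$. The eigenvalues of $t$ on it are powers of $p$, and the one of least valuation is $p^{e_j}$. Its eigenspace $W_j$ is the irreducible algebraic representation of $L$ of lowest weight $\rho-\nu_j$. The sum $V_j'$ of the other eigenspaces is $R$-stable, and $U$ acts trivially on $V_j/V_j'=W_j$. Choose a model $V_{j,\cO}$ of $V_j$ as a representation of the group scheme $\prod_{\tau}\GL_N$ over $\cO$. It is the direct sum of its weight spaces, so $V_{j,\cO}=W_{j,\cO}\oplus V'_{j,\cO}$.

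As an idele class character, $\varepsilon$ equals $|\cdot|_v$ at each finite place $v\nmid p$, and equals the norm on $(\cO_F\otimes\Z_p)^\times$. Since $\nu_1-\nu_0$ has entries $1$ in the positions of the letter $a$ and $0$ elsewhere, we have an isomorphism of $L_0$-modules
\begin{equation}\label{eq:W}
W_j\simeq W_0\otimes(\varepsilon^j\circ d)^{-1}.
\end{equation}

\begin{prop}\label{prop:weight}
Let $\kappa=\chi\varepsilon^j$, with $\chi$ of finite order and $j\in\{0,1\}$. Let $\cO'$ be the ring of integers of a finite extension of $E$ containing its values. For all large $\beta$,
\[
\rH^{\ord}\bigl(J,W_{0,\cO'}\otimes(\kappa\circ d)^{-1}\bigr)\otimes_{\cO'}\bar\Q_p\ \simeq\ \rH(J,V_j)^{\ord}_{\chi,j,\beta}.
\]
\end{prop}

\begin{proof}
Put $\eta=(\chi\circ d)^{-1}$, a character of $K_\beta$. By \eqref{eq:W}, the modules $W_{0,\cO'}\otimes(\kappa\circ d)^{-1}$ and $W_{j,\cO'}\otimes\eta$ are $L_0$-stable lattices in the same vector space. As we invert $p$, we may replace the first by the second.

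Equip $A=V_{j,\cO'}\otimes\eta$ with $\varphi=p^{-e_j}t$. This satisfies \eqref{eq:phi}, is the identity on $W_{j,\cO'}$, and is divisible by $p$ on $V'_{j,\cO'}$. Let $k\geqslant1$ and $\beta'\geqslant\max(\beta,k)$. Then $K_{\beta'}$ is block upper triangular modulo $p^k$, so
\[
0\to (V'_{j,\cO'}\otimes\eta)/p^k\to A/p^k\to (W_{j,\cO'}\otimes\eta)/p^k\to0
\]
is an exact sequence of $K_{\beta'}$-modules, compatible with $\varphi$. On cochains with values in the first term, $\Up^k=0$. Together with Lemma~\ref{lem:level} this gives
\[
\rH_\beta(J,A/p^k)^{\ord}\simeq\rH_{\beta'}(J,A/p^k)^{\ord}\simeq\rH^{\ord}\bigl(J,(W_{j,\cO'}\otimes\eta)/p^k\bigr).
\]
In the limit over $k$ we get $\rH_\beta(J,A)^{\ord}\simeq\rH^{\ord}(J,W_{j,\cO'}\otimes\eta)$.

Finally, the substitution $f(y,g)\mapsto g_pf(y,g)$ identifies $\rH_\beta(J,A)\otimes\bar\Q_p$ with the space of $K^p$-fixed vectors in $\rH(J,V_j)$ on which $K_\beta$ acts by $\eta^{-1}$. It carries $\Up$ to $p^{-e_j}\sum_uut$.
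\end{proof}

\subsection{Generic control}
Write $\varepsilon=\omega\langle\varepsilon\rangle$, where $\omega$ has finite order and $\langle\varepsilon\rangle$ takes values in $1+2p\Z_p$. Call a quotient $\Gamma$ of $\Cl$ \emph{admissible} if $\Gamma\simeq\Z_p^r$ for some $r$ and $\langle\varepsilon\rangle$ factors through $\Gamma$. Fix such a $\Gamma$ and put
\[
\Lambda=\cO[[\Gamma]]\simeq\cO[[X_1,\dots,X_r]].
\]
A continuous character $\kappa$ of $\Gamma$ extends to a homomorphism $\kappa:\Lambda\to\bar\Q_p$. For an idele $y$, let $[y]\in\Lambda^\times$ be its image in $\Gamma$. Let $l\in L_0$ act on $\bW=W_{0,\cO}\otimes_\cO\Lambda$ by $l\otimes[d(l)]^{-1}$, and put
\[
\bH_J=\rH^{\ord}(J,\bW).
\]

\begin{prop}\label{prop:control}
The $\Lambda$-modules $\bH_G$ and $\bH_P$ are finitely generated. There is a non-zero $f_0\in\Lambda$ with the following property. If $\kappa=\chi\varepsilon^j$ as in Proposition~\ref{prop:weight} factors through $\Gamma$ and $\kappa(f_0)\neq0$, then for $J=G,P$ and all large $\beta$,
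\[
\bH_J\otimes_{\Lambda,\kappa}\bar\Q_p\simeq\rH(J,V_j)^{\ord}_{\chi,j,\beta}.
\]
\end{prop}

\begin{proof}
For a regular sequence $y_1,y_2,\dots$ in the maximal ideal of $\Lambda$, put $\bH^{(k)}=\rH^{\ord}(J,\bW/(y_1,\dots,y_k))$. Since $\bW$ is free over $\Lambda$, there are exact sequences
\begin{equation}\label{eq:ses}
0\to\bH^{(k)}/y_{k+1}\to\bH^{(k+1)}\to\bH^{(k)}[y_{k+1}]\to0 .
\end{equation}
For the sequence $X_1,\dots,X_r,p$ the module $\bH^{(r+1)}$ is finite. Descending induction and the topological Nakayama lemma show that $\bH^{(0)}=\bH_J$ is finitely generated.

Choose a non-zero $f_0\in p\Lambda$ such that $\bH_G[1/f_0]$ and $\bH_P[1/f_0]$ are free over $\Lambda[1/f_0]$. Given $\kappa$, extend scalars from $\cO$ to $\cO'$, which commutes with all our constructions, and take $y_i=X_i-\kappa(X_i)$. We claim that
\[
\bH^{(k)}[1/f_0]=\bH_J[1/f_0]/(y_1,\dots,y_k)\qquad(0\leqslant k\leqslant r).
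\]
Indeed, if this holds for some $k<r$, then $y_{k+1}$ is injective on $\bH^{(k)}[1/f_0]$ by freeness, and \eqref{eq:ses} gives the claim for $k+1$. Now $\bW/(y_1,\dots,y_r)=W_{0,\cO'}\otimes(\kappa\circ d)^{-1}$, on which $f_0$ acts by $\kappa(f_0)\ne0$. The result follows from the case $k=r$ and Proposition~\ref{prop:weight}.
\end{proof}

\section{\bf Non-vanishing of twists}

\subsection{A torsion Iwasawa module}

\begin{theorem}\label{thm:torsion}
Assume {\rm(W)} and {\rm(P)}, and let $\Gamma$ be an admissible quotient of $\Cl$. There is a non-zero $f\in\cO[[\Gamma]]$ such that, for every finite order character $\chi$ of $\Gamma$,
\[
\cL(\chi)=0\quad\Longrightarrow\quad\chi(f)=0.
\]
\end{theorem}

\begin{proof}
Let $\bX$ be the quotient of $\bH_P[1/p]$ by the image of $\bH_G[1/p]$ under $\res$ and by the images of all the operators
\[
T_x-\lambda_{1,0}(x)[\det x_1]\qquad(v\notin S,\ x=(x_1,x_2)\in M_v).
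\]
It is a finitely generated $\Lambda[1/p]$-module.

We compute its fibres. Let $\kappa=\chi\varepsilon^j$ be a character of $\Gamma$ with $\kappa(f_0)\ne0$, put $\sigma=\sigma_{\chi,j}$, and let $\beta$ be large. By \eqref{eq:eigen}, the operators above specialize under $\kappa$ to $T_x-\lambda_{\chi,j}(x)$. By Lemma~\ref{lem:isolate}, $\pr_\sigma$ identifies the quotient of the finite-dimensional space $\rH(P,V_j)^{\ord}_{\chi,j,\beta}$ by their images with $\rH(\cI(\sigma),V_j)^{\ord}_{\chi,j,\beta}$. Since tensor product is right exact, Proposition~\ref{prop:control} gives
\begin{equation}\label{eq:fibre}
\bX\otimes_\kappa\bar\Q_p\simeq\operatorname{coker}\Bigl(\rH(G,V_j)^{\ord}_{\chi,j,\beta}\xrightarrow{\ \pr_\sigma\circ\res\ }\rH(\cI(\sigma),V_j)^{\ord}_{\chi,j,\beta}\Bigr).
\end{equation}

The twist of $f_0$ by $\langle\varepsilon\rangle$ is a non-zero measure on $\Gamma$, so it has non-zero integral against some finite order character $\psi$. Thus $\kappa=\psi\langle\varepsilon\rangle=(\psi\omega^{-1})\varepsilon$ satisfies $\kappa(f_0)\neq0$. For this $\kappa$ we have $j=1$, and \eqref{eq:fibre} vanishes by Theorem~\ref{thm:eis}(i). By Nakayama's lemma, $\bX$ is annihilated by some non-zero $f_1\in\Lambda$. Put $f=f_0f_1$.

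Now let $\chi$ be a finite order character of $\Gamma$ with $\chi(f)\neq0$, and take $\kappa=\chi$, $j=0$. Then $\bX\otimes_\chi\bar\Q_p=0$, so the map in \eqref{eq:fibre} is surjective. Its target is non-zero by Proposition~\ref{prop:vector}. Hence the map is non-zero, and Theorem~\ref{thm:eis}(ii) shows that $\cL(\chi)\neq0$.
\end{proof}

\subsection{The main theorems}
For cyclotomic twists one can now conclude by Weierstrass preparation. For general characters we use a theorem of Monsky \cite[Lem.~1.5 and Thm.~2.6]{Mo}. It implies that, for $\Gamma\simeq\Z_p^r$ and $0\neq f\in\cO[[\Gamma]]$, the finite order characters $\chi$ with $\chi(f)=0$ lie in a finite union of sets
\[
Z(\delta,\zeta)=\{\chi\mid\chi(\delta)=\zeta\},
\]
where $\delta$ belongs to a $\Z_p$-basis of $\Gamma$ and $\zeta$ is a root of unity of $p$-power order.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Call a set of finite order characters of $\Cl$ \emph{thin} if there is a finite set $D\subset\Cl$, disjoint from the kernel of $\langle\varepsilon\rangle$, such that each of these characters is trivial on some element of $D$. Subsets and finite unions of thin sets are thin. So is the translate of a thin set by a character of order $k$, as one sees on replacing the elements of $D$ by their $k$-th powers. We must show that the set of zeros of $\cL$ is thin.

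We first prove, by induction on $r$ and for all pairs $(\pi,\pi')$ satisfying (W) and (P), that the zeros of $\cL$ which factor through a given admissible $\Gamma\simeq\Z_p^r$ form a thin set. By Theorem~\ref{thm:torsion} and Monsky's theorem, it suffices to treat the zeros lying in one set $Z(\delta,\zeta)$. This set is the translate, by a character $\chi_1$, of the set of finite order characters of $\Gamma/\delta^{\Z_p}$. If $\langle\varepsilon\rangle(\delta)\ne1$, as is always the case for $r=1$, it is thin. Otherwise $\Gamma/\delta^{\Z_p}$ is admissible of rank $r-1$, and we apply the induction hypothesis to $(\pi\otimes\chi_1,\pi')$, which again satisfies (W) and (P).

The torsion subgroup of $\Cl$ is finite, and the quotient by it is admissible. Applying what we have proved to finitely many twists of $\pi$ gives the first assertion of the theorem.

For the second, note that $\chi\circ\N_{F/\Q}$ is the composite of $\varepsilon$ with the character of $\Z_p^\times$ corresponding to $\chi$. For $\gamma\in D$, the closed subgroup of $\Z_p^\times$ generated by $\varepsilon(\gamma)$ has finite index $C_\gamma$. At most $C_\gamma$ characters of $\Z_p^\times$ take the value $\chi_0(\gamma)^{-1}$ at $\varepsilon(\gamma)$. So we may take $C=\sum_{\gamma\in D}C_\gamma$.
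\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $\pi=\Pi$, and let $\pi'$ be the trivial representation of $\GL_1$, so that $b_{\tau,1}=0$. By \eqref{eq:gap} and \eqref{eq:a-mu}, the $a_{\tau,i}$ lie in $\frac12+\Z$, with $a_{\tau,n}\geqslant\frac32$ and $a_{\tau,n+1}\leqslant-\frac32$. Hence (W) holds, and the word is $a^nba^n$ for every $\tau$. Condition (P) is then the assumed ordinarity of type $(n,n)$, and Theorem~\ref{thm:B} applies.
\end{proof}

\subsection{Variations}
If the weight of $\pi'$ is large compared with that of $\pi$, the components of $\pi$ at $p$ may be arbitrary, for instance supercuspidal.

\begin{corollary}[No condition on $\pi$ at $p$]\label{cor:free}
Let $\pi$ be any regular unitary cuspidal representation of $\GL_n/F$. The conclusions of Theorem~\ref{thm:B} hold in each of the following cases.
\begin{itemize}
\item[(i)] $F=\Q$, and $\pi'$ is generated by a $p$-ordinary newform of level prime to $p$ whose weight $k$ satisfies $\frac{k-1}2-a_1\in\frac32+\Z_{\geqslant0}$.
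\item[(ii)] $F$ is a CM field, $m=1$, condition {\rm(W)} holds, and for each $\gp\mid p$ either $b_{\tau,1}>a_{\tau,1}$ for all $\tau\in\Sigma_\gp$, or $b_{\tau,1}<a_{\tau,n}$ for all $\tau\in\Sigma_\gp$.
\end{itemize}
\end{corollary}

\begin{proof}
In (i) we have $a_n=-a_1$ and $(b_1,b_2)=(\frac{k-1}2,\frac{1-k}2)$. So (W) holds and the word is $ba^nb$. One Satake parameter of $\pi'_p$ has valuation $\frac{1-k}2$, so $\pi'_p$ is ordinary of type $(1,1)$. In (ii) the word at $\gp$ is $ba^n$ or $a^nb$. All the remaining conditions in (P) concern a single block, and these always hold by \S\ref{sec:ord}.
\end{proof}

As in \cite{DJR}, the finiteness of the exceptional sets yields at once a simultaneous statement.

\begin{corollary}[Simultaneous non-vanishing]
For $1\leqslant i\leqslant k$, let $(\pi_i,\pi_i')$ be a pair of regular unitary cuspidal representations, of any ranks and over any number field $F_i$, satisfying {\rm(W)} and {\rm(P)} for the same prime $p$. Then
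\[
\prod_{i=1}^kL\left(\tfrac12,\bigl(\pi_i\otimes(\chi\circ\N_{F_i/\Q})\bigr)\times\pi_i'^\vee\right)\neq0
\]
for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{corollary}

\end{document}
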